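\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\gen}{\operatorname{gen}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title{Exponential growth of torsion in the homotopy groups of finite complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 55Q52, 55Q05; Secondary 55P62, 55Q51, 55P40}

\begin{abstract}
Boyde and Huang gave exponential lower bounds for the $p$-torsion in the homotopy groups of a finite suspension, at odd primes and under a hypothesis on $K$-theory. We prove exponential lower bounds for every rationally hyperbolic finite complex, at every prime, counting only cyclic summands of order at least any given $p^r$. In particular such a complex has no homotopy exponent at any prime, which is one direction of Moore's conjecture. For finite suspensions we determine the exact exponential rate of growth of the $p$-torsion.
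\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a simply connected finite $CW$-complex. Each group $\pi_i(Y)$ is a finite sum of cyclic groups. Write $\rank_0$ for the number of infinite cyclic summands and $\rank_{\Z/p^t}$ for the number of summands of order $p^t$, and put
\[
\rank_{\geq p^r}=\sum_{t\geq r}\rank_{\Z/p^t},\qquad \rank_p=\rank_{\geq p}.
\]
Thus $\rank_p$ counts torsion summands only.

The complex $Y$ is \emph{rationally hyperbolic} if $\pi_*(Y)\otimes\Q$ is infinite dimensional. F\'elix, Halperin and Thomas \cite{FHT} showed that there is then a $\delta>1$ such that, for all large $N$,
\begin{equation}\label{eq:FHT}
\sum_{i=N+2}^{N+\dim Y}\rank_0(\pi_i(Y))\geq\delta^N .
\end{equation}
The torsion is expected to be large as well. Moore's conjecture says that $Y$ is rationally hyperbolic if and only if $\pi_*(Y)$ contains $p$-torsion of unbounded order, for one and then for every prime $p$. Huang and Wu \cite{HW} began the study of the number of torsion summands, and their work leads to the following question.

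\begin{question}
Does rational hyperbolicity force the $p$-torsion in $\pi_*(Y)$ to grow exponentially? If so, at what rate?
\end{question}

The closest earlier result is due to Boyde and Huang \cite[Theorem 1.7]{BH}, building on \cite{Sel, Boy}. Let $p$ be odd and $X$ finite, and suppose that some map $\mu$ from a wedge of spheres $W$ to $\Sigma X$ is surjective on $\widetilde K^*(-)\otimes\Z/p$. Let $\varphi_\mu$ be the exponential growth rate of $H_*(\Omega W;\Q)$. They prove that, for large $N$ in a certain arithmetic progression,
\begin{equation}\label{eq:BH}
\rank_p(\pi_N(\Sigma X))\geq N^{-1-\varepsilon}\,\varphi_\mu^{\,\kappa N},\qquad \kappa=\frac{\mathrm{conn}(X)+1}{\dim(X)+1}.
\end{equation}

We improve on this in two ways. First, we obtain exponential growth with no suspension, no map $\mu$ and no restriction on $p$, and for torsion of arbitrarily high order. Second, for suspensions we replace $\varphi_\mu^\kappa$ by the optimal base. Like \eqref{eq:FHT}, and unlike \eqref{eq:BH}, our estimates are for sums over a range of degrees.

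\subsection{Results for finite complexes}
Our main theorem bounds the torsion from below by the free part.

\begin{theorem}\label{thm:main}
Let $Y$ be a simply connected finite $CW$-complex of dimension $n$, and let $p$ be any prime.
\begin{enumerate}
\item[(a)] For all large $N$,
\[
\sum_{i=N+1}^{p^{2n+1}N}\rank_p(\pi_i(Y))\geq\rank_0(\pi_N(Y)).
\]
\item[(b)] For every $r\geq1$ and $\varepsilon>0$ there is an integer $C$ such that, for all large $N$,
\[
\sum_{i=N+1}^{CN}\rank_{\geq p^r}(\pi_i(Y))\geq e^{-\varepsilon N}\rank_0(\pi_N(Y)).
\]
\end{enumerate}
\end{theorem}

The proof tries to extend a class $S^d\to\Omega Y$ over a complex with bottom cell $S^d$. The obstructions are torsion classes. Because $Y$ is finite, the original class is detected by a stable map $\Omega Y\to S^d$, and we bound the degree of this map. For suitable complexes, $K$-theory then shows that the obstructions cannot all vanish. Stunted projective spaces suffice for (a). For (b) we construct complexes with very few cells, using $v_1$-periodic homotopy.

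Combining (b) with \eqref{eq:FHT} gives the following.

\begin{corollary}\label{cor:growth}
Let $Y$ be a rationally hyperbolic simply connected finite $CW$-complex. For every prime $p$ and every $r\geq1$ there is a $\delta>1$ such that, for all large $N$,
\[
\sum_{i\leq N}\rank_{\geq p^r}(\pi_i(Y))\geq\delta^N .
\]
In particular, $Y$ has no homotopy exponent at any prime.
\end{corollary}

The last sentence is the hyperbolic direction of Moore's conjecture. It was known for torsion-free suspensions by work of Selick \cite{Sel}. At large primes it was known for two-cones (Anick \cite{Ani}) and for spaces with torsion-free loop homology (Stelzer \cite{Ste}). Further families of manifolds and polyhedral products are treated in \cite{HT, Hua, BCHST, Eld}.

Burklund and Senger \cite[Corollary A.5]{BS}, completing work of Iriye \cite{Iri}, showed that the series with coefficients $\dim(\pi_N(Y)\otimes\F_p)$ and $\dim H_N(\Omega Y;\F_p)$ have the same radius of convergence. The first series also counts the free summands, so in the hyperbolic case it does not isolate the torsion. Corollary \ref{cor:growth} covers exactly that case, and the two results together give a complete criterion.

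\begin{corollary}\label{cor:criterion}
For a simply connected finite $CW$-complex $Y$ and a prime $p$,
\[
\limsup_N\,\rank_p(\pi_N(Y))^{1/N}>1\iff\limsup_N\,(\dim H_N(\Omega Y;\F_p))^{1/N}>1 .
\]
\end{corollary}

\subsection{Results for suspensions}
For a suspension we can find the rate exactly.

\begin{theorem}\label{thm:susp}
Let $p$ be any prime and let $X$ be a connected finite $CW$-complex with $\dim\widetilde H_*(X;\F_p)\geq2$. Let $\varphi>1$ be the positive solution of
\[
\sum_i\dim\widetilde H_i(X;\F_p)\,\varphi^{-i}=1 .
\]
Then
\[
\varphi^Ne^{-O(\log^2N)}\leq\sum_{i\leq N}\rank_p(\pi_i(\Sigma X))\leq\varphi^Ne^{O(\log^3N)} .
\]
\end{theorem}

The upper bound comes from \cite{BS}, and our contribution is the lower bound. Comparing the two shows that the lower bound already holds for the sum over the last $O(\log^3N)$ degrees.

A map $\mu$ as in \eqref{eq:BH} is injective on rational homology, so $\varphi\geq\varphi_\mu$. Thus the factor $\kappa$ disappears, and the base may increase too. For example, let $X$ be a complex Grassmannian of complex dimension at least $2$. Then $\varphi^2\geq(1+\sqrt5)/2$, whereas $\varphi_\mu^\kappa$ tends to $1$ as the dimension grows.

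Section \ref{sec:algebra} collects the algebra. In Section \ref{sec:topology}, Subsections \ref{sub:detect} and \ref{sub:extend} prove Theorem \ref{thm:main}(a), Subsection \ref{sub:K} proves Theorem \ref{thm:main}(b) and the corollaries, and Subsection \ref{sub:susp} proves Theorem \ref{thm:susp}. Remark \ref{rem:open} lists what remains open.

\section{Algebra}\label{sec:algebra}

Throughout, $\nu$ is the $p$-adic valuation, $\Z_p$ is the ring of $p$-adic integers, and $\T=\Q_p/\Z_p$.

\subsection{Ranks}
For a finitely generated $\Z_{(p)}$-module $A$, let $\gen(A)$ be the least number of generators. It does not increase on passing to subquotients, and it is subadditive in extensions. Note that $\rank_{\geq p^r}(A)=\gen(p^{r-1}\Tors A)$.

\begin{lemma}\label{lem:ranks}
All modules are finitely generated over $\Z_{(p)}$.
\begin{enumerate}
\item[(i)] If $B$ has a filtration whose $\ell$ quotients are subquotients of $T_1,\dots,T_\ell$, then $\gen(p^{e\ell}B)\leq\sum_i\gen(p^eT_i)$ for every $e\geq0$.
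\item[(ii)] If $A\to B\to C\to D$ is exact, then the cokernel of $\Tors B\to\Tors C$ is generated by $\gen(A)+\gen(D)$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $A\subset B$, and let $B'\subset B$ be generated by lifts of a minimal set of generators of $p^{e'}(B/A)$. Then $p^{e+e'}B\subset B'+p^eA$. So $\gen(p^{e+e'}B)\leq\gen(p^eA)+\gen(p^{e'}(B/A))$, and we use induction on $\ell$.

(ii) Let $B'$ be the preimage of $\Tors C$. The cokernel of $B'\to\Tors C$ embeds in $D$, and $B'/\Tors B$ is free of rank at most $\gen(A)$.
\end{proof}

\subsection{Lattices}
Fix positive integers $n_0<\dots<n_\ell$, and put $t=\sum_i n_i$. A \emph{lattice of type} $(n_0,\dots,n_\ell)$ is a full $\Z_p$-lattice $M\subset\Q_p^{\ell+1}$ preserved by $\theta=\mathrm{diag}(p^{n_0},\dots,p^{n_\ell})$. We call $M$ \emph{$b$-cyclic on} $v\in M$ if $p^bM\subset\Z_p[\theta]v$. All coordinates of $v$ are then nonzero.

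\begin{lemma}\label{lem:lattice}
Let $M$ be $b$-cyclic on $v=(v_0,\dots,v_\ell)$, and let $s,c\geq0$ be integers.
\begin{enumerate}
\item[(i)] If $(x_0,0,\dots,0)\in M$, then $\nu(x_0)\geq\nu(v_0)+\ell n_0-b$.
\item[(ii)] As a lattice of type $(n_0+s,\dots,n_\ell+s)$, $M$ is $(b+s\ell)$-cyclic on $v$.
\item[(iii)] Let $I\subset\Hom(M,\T)$ be a subgroup annihilating $p^s\theta M$. Then $J=p^{s+b}I$ is cyclic, and $|J|\geq|I|\,p^{-(\ell+1)(s+b)}$. If $\phi$ generates $J$, then $\phi(v)$ has order at least $|J|\,p^{-b}$.
\item[(iv)] Let $n'>n_\ell$, and let $\gamma\colon M\to\Z/p^j$ satisfy $\gamma\theta=p^{n'}\gamma$. Suppose that $\gamma(v)$ is nonzero and has order at least $p^{t-c}$. Then
\[
M'=\{(x,z)\in M\oplus\Z_p \mid \gamma(x)\equiv z \bmod p^j\}
\]
is a $(b+c)$-cyclic lattice of type $(n_0,\dots,n_\ell,n')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $p^b(x_0,0,\dots,0)=q(\theta)v$ with $q\in\Z_p[X]$. Then $q$ is divisible by $\prod_{i\geq1}(X-p^{n_i})$, so $\nu(q(p^{n_0}))\geq\ell n_0$.

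(ii) The ring $\Z_p[\theta]$ is spanned by $1,\theta,\dots,\theta^\ell$.

(iii) The group $I$ is finite and has at most $\ell+1$ generators, which gives the bound on $|J|$. If $\phi\in p^sI$ and $p^bx=q(\theta)v$, then $p^b\phi(x)=q(0)\phi(v)$. So $\phi\mapsto p^b\phi$ factors through $\phi\mapsto\phi(v)\in\T$, and $J$ is cyclic. The same formula shows that the order of $\phi$ is at most $p^b$ times that of $\phi(v)$.

(iv) Choose $v'=(v,z)\in M'$. Then $\nu(z)\leq j-t+c$. The operator $\prod_{i\leq\ell}(\theta-p^{n_i})$ sends $v'$ to $(0,z')$ with $\nu(z')=t+\nu(z)\leq j+c$. For $w\in M'$ there is a polynomial $q$ with $p^bw-q(\theta)v'\in0\oplus p^j\Z_p$. Hence $p^{b+c}w\in\Z_p[\theta]v'$.
\end{proof}

\begin{lemma}\label{lem:log}
For $k,c\geq1$, the coefficient of $x^{kp^c}$ in $(\log(1+x))^k$ has valuation $-ck$.
\end{lemma}

\begin{proof}
Choose $\eta$ strictly between $(p^{c+1}-p^c)^{-1}$ and $(p^c-p^{c-1})^{-1}$. The function $\eta i-\nu(i)$ on positive integers has a unique minimum, at $i=p^c$. The coefficient is a sum of terms $\pm1/(i_1\cdots i_k)$ with $\sum_j i_j=kp^c$. So the term with every $i_j=p^c$ has strictly the least valuation.
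\end{proof}

\subsection{Free Lie algebras}
Let $V$ be a positively graded $\F_p$-vector space with $2\leq\dim V<\infty$. Let $h$ be its Poincar\'e polynomial, and let $\varphi>1$ satisfy $h(1/\varphi)=1$. Write $L_m(V)\subset V^{\otimes m}$ for the span of the $m$-fold graded commutators, and $U_{\leq N}$ for the part of a graded space $U$ in degrees at most $N$. Call a function of $N$ \emph{negligible} if it is $O(\varphi_0^N)$ for some $\varphi_0<\varphi$.

\begin{lemma}\label{lem:lie}
We have $\dim T(V)_{\leq N}=O(\varphi^N)$. There is a $c>0$, and for each large $N$ an integer $m\geq cN$ prime to $p$, such that
\begin{enumerate}
\item[(i)] $\dim L_m(V)_{\leq N}\geq c\,\varphi^N/N^2$;
\item[(ii)] for each fixed $s$, $\max_{j\geq2}\dim(V^{\otimes mj})_{\leq N+s}$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
The recurrence given by $1/(1-h)$ shows that $\dim T(V)_{\leq N}$ lies between two positive multiples of $\varphi^N$.

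For $0<x\leq1$ we have $\dim(V^{\otimes m})_{\leq N}\leq h(x)^mx^{-N}$. Also $\log h(e^\eta/\varphi)=\alpha\eta+O(\eta^2)$ for some $\alpha>0$. Take $x=e^\eta/\varphi$ with $\eta$ small, first positive and then negative. This shows that $\dim(V^{\otimes m})_{\leq N}$ is negligible, uniformly for $m\leq3N/(4\alpha)$ and for $m\geq5N/(4\alpha)$.

At most $N+1$ tensor powers contribute to $T(V)_{\leq N}$. So some $m$ with $3N/(4\alpha)<m\leq N$ has $\dim(V^{\otimes m})_{\leq N}\geq c_1\varphi^N/N$. If $p\mid m$, replace $m$ by $m-1$, which costs at most a factor $\dim V$. Now (ii) follows.

The standard bracketings of the Lyndon words in a basis of $V$ have distinct leading terms, so they are linearly independent. Each aperiodic word of length $m$ is one of the $m$ rotations of a Lyndon word. There are $O(N\varphi^{N/2})$ periodic words of length $m$ and degree at most $N$. This gives (i).
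\end{proof}

\section{Topology}\label{sec:topology}

From now on spaces, spectra and groups are localised at $p$, and maps are pointed. We write $K$ for $p$-adic complex $K$-theory.

\subsection{Detecting homotopy classes}\label{sub:detect}
Our first lemma bounds the orders of the $k$-invariants of a loop space. Bounds in a range of degrees were found by Arlettaz and Pointet-Tischler \cite{AP}. The proof below linearises the $p$-th power map one Postnikov stage at a time, in the manner of Poincar\'e's normal form.

\begin{lemma}\label{lem:hurewicz}
Let $X$ be a connected loop space of finite type. There is a constant $c_1$ such that for each $d\geq2$ some map $X\to K(\pi_d(X),d)$ induces multiplication by $p^{c_1+2(d-1)}$ on $\pi_d$.
\end{lemma}

\begin{proof}
Let $P_m$ be the $m$-th Postnikov section of $X$, and let $f$ denote the $p$-th power map on each $P_m$. Let $M_m$ be the wedge of Moore spaces $M(\pi_i,i)$ for $1\leq i\leq m$. Here $\pi_i=\pi_i(X)$ for $i\geq2$, and $\pi_1$ is a free complement to the torsion in $\pi_1(X)$. Then $M_m$ is a suspension. Put
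\[
K_m=SP^\infty(M_m)\simeq\prod_{i\leq m}K(\pi_i,i),
\]
and let $[p]$ be the self-map of $K_m$ induced by the degree $p$ map of $M_m$.

The simplicial chains on $K_m$ split naturally as $\bigoplus_w\mathrm{Sym}^w(\widetilde{\Z}[M_m])$, and $\mathrm{Sym}^w$ preserves simplicial homotopies \cite{Dol}. So the reduced cohomology of $K_m$, with any coefficients, splits into \emph{weights} $w\geq1$. The map $[p]^*$ acts as $p^w$ in weight $w$, and the weight one component of a class is its restriction to $M_m$.

We construct maps $\psi_m\colon K_m\to P_m$ and $\phi_m\colon P_m\to K_m$ with
\[
f\psi_m\simeq\psi_m[p],\qquad\psi_m\phi_m\simeq f^{c_m},\qquad c_m=c_1+2(m-1),
\]
such that $\psi_m$ is the identity on $\pi_m$ for $m\geq2$. Then $\phi_d$ gives the required map. For $m=1$, choose $c_1$ so that $p^{c_1}$ kills the torsion in $\pi_1(X)$. Let $\psi_1$ be the inclusion and $\phi_1$ be $p^{c_1}$ times the projection.

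For the inductive step put $\pi=\pi_{m+1}$, and let $k\in H^{m+2}(P_m;\pi)$ be the $k$-invariant. By naturality $f^*k=pk$, so $k'=\psi_m^*k$ satisfies $[p]^*k'=pk'$. The class $k'$ has no component of weight one, since $H^{m+2}(M_m;\pi)=0$. For $w\geq2$, the number $p^w-p$ is $p$ times a unit. Hence $pk'=0$, and so $[p]^*k'=0$. We obtain a map
\[
\psi\colon K_{m+1}=K_m\times K(\pi,m+1)\longrightarrow P_{m+1}
\]
which covers $\psi_m[p]$ and is the identity on fibres.

Write $+$ for the action of $H^{m+1}(-;\pi)$ on $[-,P_{m+1}]$. By naturality of the principal fibration, $f(x+u)=fx+pu$. The maps $f\psi$ and $\psi[p]$ agree after projection to $P_m$, so $f\psi=\psi[p]+u$ for some $u\in H^{m+1}(K_{m+1};\pi)$.

We claim that $u$ has no component of weight one. That component is detected on $M'=M(\pi_m,m)\vee M(\pi,m+1)$. Since $M'$ is a suspension, $f\psi$ and $\psi[p]$ both restrict on $M'$ to $p$ times the restriction of $\psi$. The action on $[M',P_{m+1}]$ is free, because $M'$ is $(m-1)$-connected and so the based mapping space from $M'$ to $P_m$ has contractible components. This proves the claim. In particular $u$ vanishes on the fibre, and so comes from $K_m$. Write $u=\sum_{w\geq2}u_w$, and put
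\[
u'=\sum_{w\geq2}\frac{p^w}{p^w-p}\,u_w,\qquad\psi_{m+1}=\psi\circ([p]\times1)+u'.
\]
Then $[p]^*u'-pu'=[p]^*u$, which says exactly that $f\psi_{m+1}\simeq\psi_{m+1}[p]$.

The map $\psi_{m+1}$ covers $\psi_m[p]^2$ and is the identity on fibres. So it exhibits $K_{m+1}$ as the homotopy pullback of $P_{m+1}\to P_m$ along $\psi_m[p]^2$. The self-map $f^{c_m+2}$ of $P_{m+1}$ covers $\psi_m[p]^2\phi_m$. It therefore factors through $\psi_{m+1}$, and this defines $\phi_{m+1}$.
\end{proof}

The next proposition is the only point in the proof of Theorem \ref{thm:main} where $Y$ has to be finite.

\begin{proposition}\label{prop:cohomotopy}
Let $Y$ be a simply connected finite complex of dimension $n\geq2$. There is a constant $c_0$ with the following property. For every $d\geq2$ and every homomorphism $\lambda\colon\pi_d(\Omega Y)\to\Z_{(p)}$, there is a stable map $\xi\colon\Sigma^\infty\Omega Y\to S^d$ such that
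\[
\deg(\xi\circ x)=p^{nd+c_0}\lambda(x)\qquad\text{for all }x\in\pi_d(\Omega Y).
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:hurewicz}, some class in $H^d(\Omega Y;\Z_{(p)})$ evaluates on $\pi_d(\Omega Y)$ as $p^{c_1+2(d-1)}\lambda$.

The spectrum $\Sigma^\infty\Omega Y$ is the limit of a tower whose $k$-th fibre is $(\Sigma^{-1}\Sigma^\infty Y)^{\wedge k}$, for $k\geq1$ \cite{Aro, AK}. This fibre is $(k-1)$-connected. So our class comes from the $(d+1)$-st stage $F$ of the tower, which is a finite spectrum of dimension at most $D=(d+1)(n-1)$.

By Cartan's computation \cite{Car}, $p$ kills the integral homology of the spectrum $H\Z_{(p)}$ in positive degrees. So it kills $H^{i+1}(H\Z_{(p)};\pi_i(S^0))$ for $i\geq1$. Climbing the Postnikov tower of $S^0$, we obtain a map $H\Z_{(p)}\to\tau_{\leq D-d}S^0$ of degree $p^{D-d}$ on $\pi_0$. The composite
\[
F\longrightarrow\Sigma^dH\Z_{(p)}\longrightarrow\Sigma^d\tau_{\leq D-d}S^0
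\]
lifts to $S^d$ because $\dim F\leq D$. The total exponent of $p$ is $c_1+2(d-1)+D-d=nd+c_1+n-3$.
\end{proof}

\subsection{An extension problem}\label{sub:extend}
Let $W$ be a finite complex whose cells, apart from the base point, have dimensions of one parity. Suppose that there is a single cell of the lowest dimension $d$. The classes in $\widetilde K^d(W)$ whose Chern character is concentrated in degree $d$ form a direct summand of rank one. Its image in $\widetilde K^d(S^d)=\Z_p$ is $p^G\Z_p$ for some $G$, which we call the \emph{index} $\ind(W)$.

The index is unchanged by suspension, and is additive under smash products by the K\"unneth formula. Every stable map $W\to S^d$ has degree divisible by $p^{\ind(W)}$ on the bottom cell.

\begin{proposition}\label{prop:count}
Let $Y$, $n$ and $c_0$ be as in Proposition \ref{prop:cohomotopy}, and let $W$ be as above, with $d\geq2$. Let $S^d=W_0\subset\dots\subset W_\ell=W$ be the suspension of a filtration by subcomplexes, in which the cells of $W_i\setminus W_{i-1}$ are all attached to $W_{i-1}$. If
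\[
\ind(W)>nd+c_0+(r-1)\ell,
\]
then
\[
\rank_0(\pi_{d+1}(Y))\leq\sum_e\rank_{\geq p^r}(\pi_{\dim e}(Y)),
\]
where $e$ runs over the cells of $W\setminus S^d$.
\end{proposition}

\begin{proof}
Let $\Pi$ be $\pi_d(\Omega Y)$ modulo torsion, and let $R_i\subset\Pi$ be the image of $[W_i,\Omega Y]$. There are exact sequences of abelian groups
\[
[W_i,\Omega Y]\longrightarrow[W_{i-1},\Omega Y]\longrightarrow\bigoplus_{e\subset W_i\setminus W_{i-1}}\pi_{\dim e-1}(\Omega Y).
\]
By parity, the attaching maps are zero in homology. The kernel of the Hurewicz map of a loop space is torsion. So the second map lands in the torsion subgroup $T_i$ of its target, and $R_{i-1}/R_i$ is a subquotient of $T_i$.

Suppose that $x\in\pi_d(\Omega Y)$ extends over $W$. Composing the extension with the map $\xi$ of Proposition \ref{prop:cohomotopy} shows that $p^{\ind(W)}$ divides $p^{nd+c_0}\lambda(x)$, for every $\lambda$. Hence $R_\ell\subset p^{(r-1)\ell+1}\Pi$. By Lemma \ref{lem:ranks}(i),
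\[
\rank_0(\Pi)\leq\gen\big(p^{(r-1)\ell}(\Pi/R_\ell)\big)\leq\sum_i\gen(p^{r-1}T_i).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
We may assume that $n\geq2$. Put $c=2n+1$ and $d=N-1=2k+j$, with $j\in\{1,2\}$. Let
\[
W=\Sigma^j\big(\mathbb{C}P^{kp^c}/\mathbb{C}P^{k-1}\big),
\]
filtered by its skeleta. Its $K$-theory is the ideal $(x^k)$ in $\Z_p[x]/(x^{kp^c+1})$. The classes with Chern character concentrated in the bottom degree are the rational multiples of $(\log(1+x))^k$ that lie in this ideal. By Lemma \ref{lem:log}, $\ind(W)\geq ck$, and this exceeds $nd+c_0$ for large $d$. The cells of $W\setminus S^d$ have distinct dimensions between $N+1$ and $p^cN$. Apply Proposition \ref{prop:count} with $r=1$.
\end{proof}

\subsection{$K$-theory}\label{sub:K}
For $r>1$, the stunted projective spaces have too many cells for Proposition \ref{prop:count} to apply. We will build complexes in which each cell adds about $d/2$ to the index. The construction is guided by Bousfield's description of $v_1$-periodic homotopy in terms of the cokernel of $\psi^p$ \cite{Bou99}.

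Let $\Phi$ be the Bousfield--Kuhn functor from pointed spaces to $K(1)$-local spectra. We use the following properties \cite{Bou01, Kuh}.
\begin{enumerate}
\item[($\Phi1$)] The functor $\Phi$ preserves homotopy fibre sequences, and $\Phi\Omega^\infty\simeq L_{K(1)}$.
\item[($\Phi2$)] Let $V$ be a finite $p$-torsion spectrum with a $v_1$-self map $\Sigma^eV\to V$. Then $[V,\Phi Z]\cong\mathrm{colim}_i[\Sigma^{ie}V,Z]$, naturally in the space $Z$, where for large $i$ we realise $\Sigma^{ie}V$ and the self-map by spaces. For infinite loop spaces this is the usual description of maps from $V$ to a $K(1)$-localisation.
\end{enumerate}
Put $h_*(Z)=K_*(\Phi Z;\T)$. The maps $Z\to\Omega\Sigma Z\to\Omega^\infty\Sigma^\infty Z$ induce
\[
E\colon h_*(Z)\to h_{*+1}(\Sigma Z),\qquad\sigma\colon h_*(Z)\to\widetilde K_*(Z;\T),
\]
with $\sigma E=\sigma$. Both commute with Bott periodicity and with the stable Adams operations $\psi^u$, $u\in\Z_p^\times$. We also use the theorem of Mahowald \cite{Mah} and Thompson \cite{Tho} on spheres, in the Pontryagin dual of the form given by Bousfield \cite{Bou99, Bou05}.
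\begin{enumerate}
\item[($\Phi3$)] For $n\geq1$, the map $\sigma$ is injective on $h_*(S^{2n+1})$, and its image in $\widetilde K_1(S^{2n+1};\T)=\T$ has order $p^n$.
\end{enumerate}

The functor $h_*$ is not a homology theory, but it is exact up to one suspension.

\begin{lemma}\label{lem:exact}
Let $A\to B\to C$ be a cofibre sequence. If $y\in h_*(B)$ maps to zero in $h_*(C)$, then $Ey$ comes from $h_{*+1}(\Sigma A)$.
\end{lemma}

\begin{proof}
By ($\Phi1$), $y$ comes from the homotopy fibre $F$ of $B\to C$, so $Ey$ comes from $\Sigma F$. The map $B\to C$ extends over $B\cup CF$. Collapsing $B$ in the source and target gives a map $\Sigma F\to\Sigma A$ over $\Sigma B$.
\end{proof}

Call a complex $Z$ \emph{sparse} if, apart from the base point, it has one cell in each of the dimensions $2n_0<\dots<2n_\ell$ and no others, where the $n_i$ are positive and even. The Chern character makes $M=\widetilde K^0(Z)$ a lattice of type $(n_0,\dots,n_\ell)$, with $\theta=\psi^p$ and $\psi^u=\mathrm{diag}(u^{n_i})$. The zeroth coordinate is restriction to the bottom cell. We identify $\widetilde K_0(Z;\T)$ with $\Hom(M,\T)$, and again write $t=\sum_in_i$.

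\begin{lemma}\label{lem:image}
Let $Z$ be sparse, let $s=4(\ell+1)$, and let $I\subset\Hom(M,\T)$ be the image of $h_s(\Sigma^sZ)$ under $\sigma$.
\begin{enumerate}
\item[(i)] For every $j\geq0$, the kernel of $\sigma$ on $h_*(\Sigma^jZ)$ is killed by $E^{2(\ell+1)}$.
\item[(ii)] The group $I$ has order at least $p^t$.
\item[(iii)] The group $I$ annihilates $p^{s/2}\theta M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z_i$ be the $2n_i$-skeleton of $Z$, and let $Z_{-1}$ be a point.

(i) By ($\Phi3$), $E$ kills the kernel of $\sigma$ for every sphere of dimension at least $2$. So if $\sigma y=0$, then $Ey$ maps to zero on the top cell. By Lemma \ref{lem:exact}, $E^2y$ comes from some $y'\in h_*(\Sigma^{j+2}Z_{\ell-1})$. Since $\widetilde K_*(Z_{\ell-1};\T)\to\widetilde K_*(Z;\T)$ is injective, $\sigma y'=0$. Now use induction on $\ell$.

(ii) Consider the cofibre sequence $\Sigma Z_i\to S^{2n_i+1}\to\Sigma^2Z_{i-1}$, and let $y\in h_1(S^{2n_i+1})$. The image of $y$ in $h_1(\Sigma^2Z_{i-1})$ lies in the kernel of $\sigma$ by parity, so $E^{2i}$ kills it. By Lemma \ref{lem:exact}, $E^{2i+1}y$ lifts to $\Sigma^{2i+2}Z_i$, and $2i+2\leq s$. Hence, by ($\Phi3$), the image of $I\cap\widetilde K_0(Z_i;\T)$ in $\widetilde K_0(S^{2n_i};\T)$ has order at least $p^{n_i}$. Multiply these bounds over $i$.

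(iii) The spectrum representing $K_*(-;\T)$ is a filtered colimit of finite $p$-torsion spectra. So any $y\in h_s(\Sigma^sZ)$ is in the image of a map $V\to\Phi(\Sigma^sZ)$ with $V$ finite and $p$-torsion. By ($\Phi2$), $\sigma y$ is then in the image of a map of spaces $\Sigma^{ie}V\to\Sigma^sZ$, where $i$ is as large as we like. The group $\widetilde K^0(\Sigma^{ie}V)$ has a fixed finite exponent, and each double suspension multiplies $\psi^p$ by $p$. So $\psi^p$ vanishes on it for large $i$. Therefore $\sigma y$ annihilates $\psi^p\widetilde K^0(\Sigma^sZ)=p^{s/2}\theta M$.
\end{proof}

Fix a topological generator $g$ of $\Z_p^\times$ if $p$ is odd, and put $g=3$ if $p=2$. In both cases the closed subgroup generated by $g^2$ contains $1+p^3\Z_p$.

\begin{lemma}\label{lem:descent}
Let $F$ be a $K(1)$-local spectrum, and let $y\in K_i(F;\T)$ be fixed by $\psi^g$. Then $y+\psi^{-1}y$ is the Hurewicz image of a class in $\pi_i(F;\T)$.
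\end{lemma}

\begin{proof}
With coefficients in $\T$, the spectrum $F$ is the fibre of $\psi^g-1$ on $KO\wedge F$ \cite{Bou79}. The realification of $y$ is fixed by $\psi^g$, so it lifts to $\pi_i(F;\T)$. Its complexification is $y+\psi^{-1}y$.
\end{proof}

\begin{proposition}\label{prop:sparse}
For each $\ell\geq0$ there is a $b$ with the following property. There are sparse complexes $Z$ with $\ell+1$ cells and arbitrarily large $n_0$ for which $\widetilde K^0(Z)$ is $b$-cyclic. These complexes satisfy $\ind(Z)\geq\ell n_0-b$.
\end{proposition}

\begin{proof}
The last sentence is Lemma \ref{lem:lattice}(i). For the rest we use induction on $\ell$, starting with spheres. Let $Z$ be sparse with $\ell+1$ cells and $n_0$ large, and let $M=\widetilde K^0(Z)$ be $b$-cyclic on $v$. Below, $O(1)$ denotes a quantity bounded in terms of $p$, $\ell$ and $b$ only.

Take $s$ and $I$ from Lemma \ref{lem:image}. By Lemma \ref{lem:lattice}(iii), the group $J=p^{s/2+b}I$ is cyclic. If $\phi$ generates it, then $\phi(v)$ has order at least $p^{t-O(1)}$.

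The group $J$ is preserved by the Adams operations, so $\phi\circ\psi^g=\chi\phi$ for some $\chi\in\Z_p$. The characteristic polynomial of $\psi^g$ gives
\[
\prod_i(\chi-g^{n_i})\equiv0\pmod{|J|}.
\]
Since $n_0$ is large, $|J|\geq p^{3(\ell+1)}$, and so $\chi\equiv g^{n_i}\pmod{p^3}$ for some $i$. Hence $\chi\equiv g^k\pmod{|J|}$ for an even integer $k$. By Bott periodicity, regard $\phi$ as an element of $\widetilde K_{2k}(Z;\T)$. It is then fixed by $\psi^g$. It is also fixed by $\psi^{-1}$, because $k$ and the $n_i$ are even.

Choose $y\in h_{2k+s}(\Sigma^sZ)$ with $\sigma y=\phi$, and put $Z^+=\Sigma^{2s}Z$. The class $\psi^gy-y$ lies in the kernel of $\sigma$. By Lemma \ref{lem:image}(i), $E^sy\in h_{2k+2s}(Z^+)$ is fixed by $\psi^g$. By Lemma \ref{lem:descent}, there is a class in $\pi_{2k+2s}(\Phi Z^+;\T)$ whose image in $\widetilde K_*(Z;\T)$ is $2\phi$. This class comes from homotopy with coefficients in some $\Z/p^j$. By ($\Phi2$), it is represented by a map from a Moore space
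\[
\gamma\colon P^{2n'}(p^j)\longrightarrow Z^+,
\]
where we may take $n'$ even and larger than $n_\ell+s$. The $v_1$-self map is an isomorphism in $K$-theory. So $\gamma^*(v)\in\widetilde K^0(P^{2n'}(p^j))=\Z/p^j$ has the same order as $2\phi(v)$, which is at least $p^{t-O(1)}$.

Let $Z'$ be the homotopy pushout of $\gamma$ and the pinch map $P^{2n'}(p^j)\to S^{2n'}$. Then $Z'\simeq Z^+\cup e^{2n'}$ is sparse with $\ell+2$ cells. By the Mayer--Vietoris sequence,
\[
\widetilde K^0(Z')=\{(x,z)\in\widetilde K^0(Z^+)\oplus\Z_p\mid\gamma^*(x)\equiv z\bmod p^j\}.
\]
The lattice $\widetilde K^0(Z^+)$ has type $(n_0+s,\dots,n_\ell+s)$, and it is $(b+s\ell)$-cyclic on $v$ by Lemma \ref{lem:lattice}(ii). Its exponents sum to $t+O(1)$. So Lemma \ref{lem:lattice}(iv) applies with $c=O(1)$, and $\widetilde K^0(Z')$ is $O(1)$-cyclic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Apply Proposition \ref{prop:sparse} with $\ell=2n+2$. We obtain a sparse complex $Z$ whose bottom dimension $m=2n_0$ satisfies
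\[
m>b+(r-1)\ell,\qquad \varepsilon m>\log(\ell+1),\qquad\ind(Z)\geq(n+1)m-b .
\]
Write $d=N-1=mk+j$ with $1\leq j\leq m$, and put $W=\Sigma^jZ^{\wedge k}$. Number the cells of $Z$ from $0$ to $\ell$, and filter the product cells of $W$ by the sum of their numbers. This filtration has length $\ell k$ and is of the kind required in Proposition \ref{prop:count}. We have
\[
\ind(W)-nd-c_0-(r-1)\ell k\geq k\big(m-b-(r-1)\ell\big)-nm-c_0,
\]
which is positive for large $N$. The complex $W$ has $(\ell+1)^k\leq e^{\varepsilon N}$ cells. Those outside $S^d$ have dimensions between $N+1$ and $N\dim Z$. So Proposition \ref{prop:count} gives the result with $C=\dim Z$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:growth} and \ref{cor:criterion}]
Let $\delta$ be as in \eqref{eq:FHT}. Choose $\varepsilon<\log\delta$, and take $C$ from Theorem \ref{thm:main}(b). For large $N$ put $N'=\lfloor N/C\rfloor-n$. By \eqref{eq:FHT}, some $i\in[N'+2,N'+n]$ has $\rank_0(\pi_i(Y))\geq\delta^{N'}/n$. Since $Ci\leq N$, the sum in Corollary \ref{cor:growth} is at least $e^{-\varepsilon(N'+n)}\delta^{N'}/n$. This grows exponentially in $N$.

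By \cite[Corollary A.5]{BS}, the right hand condition in Corollary \ref{cor:criterion} is equivalent to the same condition on $\rank_0(\pi_N(Y))+\rank_p(\pi_N(Y))$. If $Y$ is not rationally hyperbolic, the first term is eventually zero. If it is, both conditions hold by Corollary \ref{cor:growth}.
\end{proof}

\subsection{Suspensions}\label{sub:susp}
We use two bounds from \cite{BS}. First, $\gen(\pi_k(S^0))\leq e^{O(\log^3k)}$ for the stable stems. Second, for $Y$ simply connected and of finite type,
\[
\gen(\pi_N(Y))\leq e^{O(\log^3N)}\dim H_*(\Omega Y;\F_p)_{\leq N}.
\]

\begin{proof}[Proof of Theorem \ref{thm:susp}]
Put $V=\widetilde H_*(X;\F_p)$, so that $H_*(\Omega\Sigma X;\F_p)=T(V)$. The upper bound follows from the second estimate above and Lemma \ref{lem:lie}. For the lower bound, let $N$ be large, take $m$ from Lemma \ref{lem:lie}, and put $A=X^{\wedge m}$.

\emph{Step 1: a stable retract.} We use the Lie idempotent, as in the decompositions of Selick and Wu \cite{SW}. Let $\beta$ be the composite
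\[
\Sigma^\infty A\longrightarrow\Sigma^\infty\Omega\Sigma X\longrightarrow\Sigma^\infty A
\]
of the iterated Samelson product and the projection from the James splitting. In homology with field coefficients, the Samelson product induces the left-normed bracket modulo longer tensors. So $\beta_*$ is the left-normed bracket, and $\beta_*^2=m\beta_*$ by the Dynkin--Specht--Wever relation.

As $p\nmid m$, the spectrum $\Sigma^\infty A$ is the wedge of the telescopes of $\beta$ and $m-\beta$. Let $Z$ be the first of these. Then $H_*(Z;\F_p)=L_m(V)$, and the composite of $\beta$ with the projection to $Z$ has a right inverse.

\emph{Step 2: stable torsion.} We claim that, for some $s\geq0$ depending only on $X$ and $p$,
\begin{equation}\label{eq:stable}
\sum_{i\leq N+s}\rank_p(\pi_i(Z))\geq\varphi^Ne^{-O(\log^2N)}.
\end{equation}

Suppose first that $H_*(X)$ has $p$-torsion. Let $\mathcal A$ be the Steenrod algebra, which has $\dim\mathcal A_{\leq N}\leq e^{O(\log^2N)}$. The Postnikov tower of $Z$ gives
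\[
\dim L_m(V)_{\leq N}\leq\dim\mathcal A_{\leq N}\cdot\sum_{i\leq N}\gen(\pi_i(Z)).
\]
The free summands contribute at most $\dim T(\widetilde H_*(X;\Q))_{\leq N}$ to the sum. This is negligible, since the Poincar\'e polynomial of $\widetilde H_*(X;\Q)$ is less than $1$ at $1/\varphi$. So \eqref{eq:stable} follows from Lemma \ref{lem:lie}(i), with $s=0$.

Now suppose that $H_*(X)$ has no $p$-torsion. Let $R$ be Ravenel's Thom spectrum of $\Omega SU(k)\to BU$ \cite{Rav}, where $2k-2>\dim X$. It is a ring spectrum whose homology is polynomial on $k-1$ generators of even degree, and $R\to MU$ is $(2k-1)$-connected.

Some $\pi_s(R)$ contains $p$-torsion. Otherwise $\pi_*(R)$ would be concentrated in even degrees, and the unit of $R$ would extend over $MU$. The image of $H^*(R;\F_p)$ in $H^*(MU;\F_p)$ would then contain the $\mathcal A$-module generated by the Thom class. That module is the quotient of $\mathcal A$ by the ideal generated by the Bockstein, and it grows faster than any polynomial, a contradiction.

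Every reduced homology class of $X$ lifts to $MU_*(X)$, hence to $R_*(X)$. By taking products and retracts, every homology class of $Z$ lifts to $R_*(Z)$. So $R\wedge Z$ is a wedge of suspensions of $R$, indexed by a basis of $L_m(V)$. Therefore
\[
\sum_{i\leq N+s}\rank_p(\pi_i(R\wedge Z))\geq\dim L_m(V)_{\leq N}.
\]
The spectral sequence $H_*(R;\pi_*(Z))\Rightarrow\pi_*(R\wedge Z)$ collapses rationally, so its differentials take torsion values. Hence the torsion in $E^\infty$ is a subquotient of the torsion in $E^2$. Since $H_*(R)$ is free and grows polynomially, the left hand side above is at most $N^{O(1)}\sum_{i\leq N+s}\rank_p(\pi_i(Z))$. This proves \eqref{eq:stable}.

\emph{Step 3: desuspension.} Let $F$ be the homotopy fibre of $A\to\Omega^\infty\Sigma^\infty A$. The $j$-th layer of the Goodwillie tower of $A$ is $\Omega^\infty D_j$, where $D_j=(\partial_j\wedge A^{\wedge j})_{h\Sigma_j}$ and $\partial_j$ is a finite wedge of spheres of dimension $1-j$. The map from $A$ to the $j$-th stage is at least $(j+1)(m-1)$-connected \cite{Goo, Joh}. Since $m\geq cN$, the groups $\pi_i(F)$ with $i\leq N+s$ involve only the layers with $2\leq j\leq j_0$, for a constant $j_0$.

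The trivial $\F_p[\Sigma_j]$-module has a projective resolution of polynomial growth. So the homotopy orbit spectral sequence gives
\[
\dim H_*(D_j;\F_p)_{\leq N+s}\leq N^{O(1)}\dim(V^{\otimes mj})_{\leq N+s+j},
\]
which is negligible by Lemma \ref{lem:lie}(ii). A minimal cell structure on $D_j$ and the bound on the stable stems now show that $\sum_{i\leq N+s}\gen(\pi_i(F))$ is negligible.

By Step 1, $\beta$ induces a surjection $\Tors\pi_i(\Sigma^\infty A)\to\Tors\pi_i(Z)$. Its composite with $\Tors\pi_i(A)\to\Tors\pi_i(\Sigma^\infty A)$ factors through $\Tors\pi_i(\Omega\Sigma X)$. By Lemma \ref{lem:ranks}(ii),
\[
\rank_p(\pi_{i+1}(\Sigma X))\geq\rank_p(\pi_i(Z))-\gen(\pi_i(F))-\gen(\pi_{i-1}(F)).
\]
Sum over $i\leq N+s$ and use \eqref{eq:stable}. Shifting $N$ by the constant $s+1$ completes the proof.
\end{proof}

\begin{remark}\label{rem:open}
Huang and Theriault \cite[Conjecture 1.6]{HT} conjecture that Corollary \ref{cor:growth} holds with $\rank_{\Z/p^r}$ in place of $\rank_{\geq p^r}$. We do not prove this, because our obstructions bound orders from below only. For the same reason our results do not contain the homological theorem \cite[Theorem 1.2]{BH}, which also allows infinite complexes. We do not know whether the rate in Theorem \ref{thm:susp} is that of $H_*(\Omega Y;\F_p)$ for finite complexes $Y$ other than suspensions, and the constants in Theorem \ref{thm:main} are not meant to be sharp. The elliptic direction of Moore's conjecture is not addressed here.
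\end{remark}

\begin{thebibliography}{BCHST}

\bibitem[AK]{AK} S.~T. Ahearn and N.~J. Kuhn, \emph{Product and other fine structure in polynomial resolutions of mapping spaces}, Algebr. Geom. Topol. \textbf{2} (2002), 591--647.

\bibitem[Ani]{Ani} D.~J. Anick, \emph{Homotopy exponents for spaces of category two}, Lecture Notes in Math. \textbf{1370}, Springer, 1989.

\bibitem[AP]{AP} D.~Arlettaz and N.~Pointet-Tischler, \emph{Postnikov invariants of H-spaces}, Fund. Math. \textbf{161} (1999), 17--35.

\bibitem[Aro]{Aro} G.~Arone, \emph{A generalization of Snaith-type filtration}, Trans. Amer. Math. Soc. \textbf{351} (1999), 1123--1150.

\bibitem[BCHST]{BCHST} S.~Basu, S.~Chenery, R.~Huang, L.~Stanton and S.~Theriault, \emph{Local inertness of Poincar\'e duality complexes}, arXiv:2608.17563.

\bibitem[Bou79]{Bou79} A.~K. Bousfield, \emph{The localization of spectra with respect to homology}, Topology \textbf{18} (1979), 257--281.

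\bibitem[Bou99]{Bou99} A.~K. Bousfield, \emph{The $K$-theory localizations and $v_1$-periodic homotopy groups of $H$-spaces}, Topology \textbf{38} (1999), 1239--1264.

\bibitem[Bou01]{Bou01} A.~K. Bousfield, \emph{On the telescopic homotopy theory of spaces}, Trans. Amer. Math. Soc. \textbf{353} (2001), 2391--2426.

\bibitem[Bou05]{Bou05} A.~K. Bousfield, \emph{On the $2$-primary $v_1$-periodic homotopy groups of spaces}, Topology \textbf{44} (2005), 381--413.

\bibitem[Boy]{Boy} G.~Boyde, \emph{$p$-hyperbolicity of homotopy groups via $K$-theory}, arXiv:2101.04591.

\bibitem[BH]{BH} G.~Boyde and R.~Huang, \emph{Some asymptotic formulae for torsion in homotopy groups}, arXiv:2301.02497.

\bibitem[BS]{BS} R.~Burklund, \emph{How big are the stable homotopy groups of spheres?}, with an appendix joint with A.~Senger, arXiv:2203.00670.

\bibitem[Car]{Car} H.~Cartan, \emph{Alg\`ebres d'Eilenberg--MacLane et homotopie}, S\'eminaire Henri Cartan \textbf{7} (1954/55).

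\bibitem[Dol]{Dol} A.~Dold, \emph{Homology of symmetric products and other functors of complexes}, Ann. of Math. \textbf{68} (1958), 54--80.

\bibitem[Eld]{Eld} B.~Eldridge, \emph{Homotopy exponents of polyhedral products}, arXiv:2605.08707.

\bibitem[FHT]{FHT} Y.~F\'elix, S.~Halperin and J.-C. Thomas, \emph{Exponential growth and an asymptotic formula for the ranks of homotopy groups of a finite $1$-connected complex}, Ann. of Math. \textbf{170} (2009), 443--464.

\bibitem[Goo]{Goo} T.~G. Goodwillie, \emph{Calculus III: Taylor series}, Geom. Topol. \textbf{7} (2003), 645--711.

\bibitem[Hua]{Hua} R.~Huang, \emph{Local hyperbolicity, inert maps and applications in Moore's conjecture}, arXiv:2504.09787.

\bibitem[HT]{HT} R.~Huang and S.~Theriault, \emph{Exponential growth in the rational homology of free loop spaces and in torsion homotopy groups}, arXiv:2105.04426.

\bibitem[HW]{HW} R.~Huang and J.~Wu, \emph{Exponential growth of homotopy groups of suspended finite complexes}, arXiv:1706.02918.

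\bibitem[Iri]{Iri} K.~Iriye, \emph{On the ranks of homotopy groups of a space}, Publ. Res. Inst. Math. Sci. \textbf{23} (1987), 209--213.

\bibitem[Joh]{Joh} B.~Johnson, \emph{The derivatives of homotopy theory}, Trans. Amer. Math. Soc. \textbf{347} (1995), 1295--1321.

\bibitem[Kuh]{Kuh} N.~J. Kuhn, \emph{A guide to telescopic functors}, Homology Homotopy Appl. \textbf{10} (2008), no.~3, 291--319.

\bibitem[Mah]{Mah} M.~Mahowald, \emph{The image of $J$ in the $EHP$ sequence}, Ann. of Math. \textbf{116} (1982), 65--112.

\bibitem[Rav]{Rav} D.~C. Ravenel, \emph{Localization with respect to certain periodic homology theories}, Amer. J. Math. \textbf{106} (1984), 351--414.

\bibitem[Sel]{Sel} P.~Selick, \emph{On conjectures of Moore and Serre in the case of torsion-free suspensions}, Math. Proc. Cambridge Philos. Soc. \textbf{94} (1983), 53--60.

\bibitem[SW]{SW} P.~Selick and J.~Wu, \emph{On natural coalgebra decompositions of tensor algebras and loop suspensions}, Mem. Amer. Math. Soc. \textbf{148} (2000), no.~701.

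\bibitem[Ste]{Ste} M.~Stelzer, \emph{Hyperbolic spaces at large primes and a conjecture of Moore}, Topology \textbf{43} (2004), 667--675.

\bibitem[Tho]{Tho} R.~D. Thompson, \emph{The $v_1$-periodic homotopy groups of an unstable sphere at odd primes}, Trans. Amer. Math. Soc. \textbf{319} (1990), 535--559.

\end{thebibliography}

\end{document}
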